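# Local Minimality of the Entropy of Higher Rank Symmetric Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the minimal entropy conjecture in a Gromov–Hausdorff neighbourhood of every closed irreducible locally symmetric manifold of non-compact type and rank at least two. The competing manifold may have any topology and is subject to no curvature or bi-Lipschitz bound; equality holds only for homotheties. In particular the locally symmetric metric is a strict local minimum of the normalized volume entropy in the $C^0$ topology. No symmetric space of higher rank is excluded. The global conjecture is not proved.

## 1. Introduction

Let $(Y,g)$ be a closed Riemannian $n$-manifold. Its *volume entropy* $\operatorname{Ent}(Y,g)$ is the exponential growth rate of the volume of balls in the universal cover. We set
$$\operatorname{VolEnt}(Y,g)=\operatorname{Vol}(Y,g)^{1/n}\operatorname{Ent}(Y,g),\qquad \operatorname{MinEnt}(Y)=\inf_g\operatorname{VolEnt}(Y,g).$$

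Katok [Ka] computed $\operatorname{MinEnt}$ for surfaces. Besson, Courtois and Gallot [BCG] showed that negatively curved locally symmetric metrics realize it in every dimension. Building on their barycentre method and on work of Souto [Sou], Pieroni [Pi] computed it for all closed orientable $3$-manifolds. In these results the model spaces have rank one. The main open problem of the subject is to remove this restriction.

Let $(M,g_0)$ be a closed locally symmetric manifold of non-compact type. Call $g_0$ *balanced* if $h_i^2/n_i$ is the same for all de Rham factors of the universal cover, where $h_i$ and $n_i$ are the entropy and the dimension of the factor. This is automatic when there is one factor. In general it singles out the minimum of $\operatorname{VolEnt}$ among the rescalings of the factors [CF1].

**Conjecture 1.1** (Katok, Gromov, Besson–Courtois–Gallot; see [CF2]). *If $g_0$ is balanced and $f:(Y,g)\to(M,g_0)$ is a continuous map of closed oriented $n$-manifolds, then $\operatorname{VolEnt}(Y,g)^n\ge|\deg f|\operatorname{VolEnt}(M,g_0)^n$.*

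The conjecture is known for products of rank one spaces of dimension at least three [CF1], and for products of hyperbolic planes [Me]. For an irreducible symmetric space of higher rank, Knieper [Kn] proved minimality within the conformal class. Non-sharp inequalities follow from the positivity of the simplicial volume [LS, Bu]. The sharp problem is described as wide open in [So], and we know of no published proof, for any such space, that $g_0$ is even a local minimum.

We shall assume:

> **(HR)** No finite cover of $M$ has rank one, or splits isometrically with a factor of rank one.

This holds for every irreducible $M$ of rank at least two, and for products of such manifolds.

**Theorem 1.2.** *Let $(M,g_0)$ be a closed, oriented, balanced locally symmetric $n$-manifold of non-compact type satisfying (HR). There exists $\varepsilon>0$ with the following property. Let $(Y,g)$ be a closed, connected, oriented Riemannian $n$-manifold, and let $f:Y\to M$ be a continuous map of degree one such that*
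$$|d_0(f(y),f(y'))-d(y,y')|\le\varepsilon\qquad\text{for all }y,y'\in Y.\tag{1.1}$$
*Then $\operatorname{VolEnt}(Y,g)\ge\operatorname{VolEnt}(M,g_0)$, with equality if and only if $f$ is homotopic to a homothety.*

Taking $f=\mathrm{id}$, and using [BCG] in rank one, we obtain:

**Corollary 1.3.** *On every closed, oriented, irreducible locally symmetric manifold of non-compact type, the balanced metric is a local minimum of $\operatorname{VolEnt}$ for the $C^0$ topology. In dimension at least three the minimum is strict, up to homothety.*

The inequality comes with a quadratic remainder (Theorem 6.1). The constant $\varepsilon$ is obtained by compactness and depends on $M$. We make no claim about manifolds far from $(M,g_0)$.

The classical barycentre method seeks a pointwise bound on a Jacobian. In higher rank the Hessian of a Busemann function vanishes along flats, and the sharp bound is not available. We use the measures of [BCG], but we average their logarithmic densities against the *Haar* measure of the Furstenberg boundary, and we estimate the Jacobian only after integration. This expresses $\operatorname{Vol}(Y)-\operatorname{Vol}(M)$ as a positive term plus a single cross term. Near $g_0$ the cross term is governed by a cohomological equation along the Weyl chamber flow. The flats, which obstruct the classical argument, are what allow us to solve this equation.

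Several ideas are borrowed. The linear averaging of $1$-Lipschitz functions is that of Burago and Ivanov [BI], and Lemma 5.1 is close to Ivanov's semicontinuity of volume [Iv]. Lemma 3.3 is the "higher rank trick" of Katok and Spatzier [KS]. The energy identity of Section 3 and the reduction to divergence-free tensors follow the pattern of [GK] and [CDS].

The paper is organized as follows. Section 2 recalls the structure of symmetric spaces. Section 3 treats the linearized problem, and is the only place where (HR) is essential. Section 4 gives a formula for the excess of volume in terms of an arbitrary map homotopic to $f$. Section 5 chooses this map, and Section 6 proves the lower bound.

## 2. Basics on symmetric spaces

We refer to [Eb] for this section. Write $M=\Gamma\backslash X$, with $X=G/K$ and $G=\operatorname{Isom}^0(X)$. Let $o=K$ be the base point and $h_0=\operatorname{Ent}(M,g_0)$. Until Section 6.3 we assume that $\Gamma\subset G$. Note that $n\ge4$.

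### 2.1. Roots

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition, and let $\mathfrak a\subset\mathfrak p$ be maximal abelian. List the positive roots $\alpha_j$ with multiplicity. There are an orthonormal basis $(P_j)$ of $\mathfrak p\ominus\mathfrak a$ and elements $K_j\in\mathfrak k$ such that
$$[H,P_j]=\alpha_j(H)K_j,\qquad [H,K_j]=\alpha_j(H)P_j\qquad(H\in\mathfrak a).$$
Put $N_j^\pm=P_j\pm K_j$. The $N_j^+$ span the Lie algebra of the Iwasawa subgroup $N$.

We have $\sum_j\alpha_j=h_0\langle H_0,\cdot\rangle$ for a unit vector $H_0\in\mathfrak a$, and $a_j:=\alpha_j(H_0)>0$. Complete $H_0$ to an orthonormal basis $(H_i)$ of $\mathfrak a$.

### 2.2. The Furstenberg boundary

Let $\mathcal F=G/P$ be the $G$-orbit of the endpoint of the ray $\exp(tH_0)o$. For $\xi\in\mathcal F$, let $b_\xi$ be the Busemann function which vanishes at $o$ and *increases* towards $\xi$. Let $\nu_x$ be the probability measure on $\mathcal F$ invariant under the stabilizer of $x$. Then
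$$d\nu_x/d\nu_o(\xi)=e^{h_0b_\xi(x)}.$$
We write $\mathbb E$ for integration against $\nu_x$.

For $H\in\mathfrak a$, define a vector field by $v_H(go,gP)=g_*H$. Put $v=v_{H_0}=\nabla b_\xi$. Since $\operatorname{div}v_H=-\sum_j\alpha_j(H)$, we have
$$\operatorname{div}\big(e^{h_0b_\xi}v_H\big)=0.\tag{2.1}$$
The component of $v$ in the $i$-th de Rham factor has length $h_i/h_0$. Since $g_0$ is balanced, Schur's lemma gives
$$\mathbb E[v\otimes v]=\tfrac1n\operatorname{Id}.\tag{2.2}$$

The map $g\mapsto(go,gP)$ sends Haar measure to $d\nu_x(\xi)\,dx$. For fixed $g$, the map $s\mapsto gso$ is a diffeomorphism from $\exp(\mathfrak a)N$ onto $X$. It sends the left-invariant fields $H_i$ and $N_j^+$ to the orthonormal frame $(gs)_*H_i$, $(gs)_*P_j$.

## 3. The linearized problem

Consider $\Gamma$-equivariant families $\eta=(\eta_\xi)_{\xi\in\mathcal F}$ of $1$-forms on $X$ with $\|\eta\|^2:=\int_M\mathbb E|\eta|^2<\infty$. Such a family is *closed* if $d\eta_\xi=0$ in the sense of distributions. It is *centred* if $\int_M\mathbb E[\eta(v_H)]=0$ for all $H\in\mathfrak a$. This section proves the following result.

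**Theorem 3.1.** *Let $p$ be an $L^2$ field of symmetric endomorphisms of $TM$ with $\operatorname{div}p=0$. Let $\eta$ be closed and centred, and suppose that $\eta(v)=\langle pv,v\rangle$ almost everywhere. Then*
$$\int_M\mathbb E[\eta(pv)]\le\tfrac18\|\eta\|^2 .$$

### 3.1. The equations on $\Gamma\backslash G$

Elements of $\mathfrak g$ act on functions on $\Gamma\backslash G$ as left-invariant vector fields. Define functions in $L^2(\Gamma\backslash G)$ by
$$\eta_i=\eta_{gP}(g_*H_i),\qquad\zeta_j^+=\eta_{gP}(g_*P_j),$$
$$p_i=\langle p\,g_*H_0,g_*H_i\rangle,\qquad q_j=\langle p\,g_*H_0,g_*P_j\rangle .$$
Put $\psi=p_0=\eta_0$. The functions $p_i$ and $q_j$ are $K$-finite. Closedness of $\eta$ gives
$$H_0\eta_i=H_i\psi,\qquad (H_0-a_j)\zeta_j^+=N_j^+\psi .\tag{3.1}$$
Since $p$ is a divergence-free symmetric tensor, we also have
$$K_j\psi=-2a_jq_j,\qquad \sum_iH_ip_i+\sum_jP_jq_j=0.\tag{3.2}$$
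We must prove that
$$\sum_i\langle\eta_i,p_i\rangle+\sum_j\langle\zeta_j^+,q_j\rangle\le\tfrac18\sum_j\|\zeta_j^+\|^2.\tag{3.3}$$

As $\Gamma$ is cocompact, $L^2(\Gamma\backslash G)$ is a Hilbert sum of irreducible representations with finite multiplicities. The isotypic projections preserve (3.1) and (3.2). It therefore suffices to prove (3.3) in each isotypic component, with $\langle\cdot,\cdot\rangle$ denoting the real part of the Hermitian product. In such a component, $K$-finite vectors are smooth and their derivatives are $K$-finite.

In the trivial component, $\eta_i=0$ because $\eta$ is centred, and $\zeta_j^+=0$ by (3.1). So we fix a non-trivial component $\pi$, and we put $U_t=\pi(\exp tH_0)$.

### 3.2. The higher rank trick

**Lemma 3.2.** *There is an index $i$ such that, for all $K$-finite vectors $w,w'$ in $\pi$,*
$$|\langle U_t\,\pi(\exp sH_i)w,w'\rangle|\le Ce^{-c(|s|+|t|)},$$
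*where $C,c>0$ may depend on $\pi$, $w$ and $w'$.*

*Proof.* Let $G_\pi$ be the product of the simple factors of $G$ which act non-trivially. The $K$-finite coefficients of a non-trivial irreducible unitary representation of a simple group with finite centre decay exponentially [Co, CHH]. Hence those of $\pi$ decay exponentially on $G_\pi$.

Suppose that $G_\pi$ has rank one. Then $\Gamma\backslash G$ carries a non-constant function invariant under the other factors, so the projection of $\Gamma$ to $G_\pi$ is not dense. It is therefore discrete, and $\Gamma$ virtually splits accordingly [Ra, Chapter V]. This contradicts (HR).

So $G_\pi$ has rank at least two. The projection of $H_0$ to its Lie algebra is non-zero, and we choose $H_i$ with a linearly independent projection. ∎

By density, $U_t\to0$ weakly as $t\to\pm\infty$. For $K$-finite $w$, set
$$u^+(w)=-\int_0^\infty\langle U_t\psi,w\rangle\,dt,\qquad u^-(w)=\int_{-\infty}^0\langle U_t\psi,w\rangle\,dt.$$

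**Lemma 3.3.** $u^+=u^-$.

*Proof.* Take $i$ as in Lemma 3.2. Put $V_s=\pi(\exp sH_i)$ and $\beta(s)=\int_{\mathbb R}\langle U_tV_s\psi,w\rangle\,dt$. By (3.1),
$$\beta'(s)=\int_{\mathbb R}\langle U_tV_sH_0\eta_i,w\rangle\,dt=\lim_{T\to\infty}\langle(U_T-U_{-T})V_s\eta_i,w\rangle=0.$$
By Lemma 3.2, $\beta(s)\to0$ as $s\to\infty$. Hence $u^-(w)-u^+(w)=\beta(0)=0$. ∎

### 3.3. Proof of Theorem 3.1

Write $u=u^\pm$. The operator $H_0$ is skew-adjoint, so $H_0\pm a_j$ is invertible. Define $\zeta_j^-=(H_0+a_j)^{-1}N_j^-\psi$. From $U_tN_j^\pm=e^{\pm a_jt}N_j^\pm U_t$ we get the norm-convergent expressions
$$\zeta_j^+=-\int_0^\infty N_j^+U_t\psi\,dt,\qquad\zeta_j^-=\int_{-\infty}^0N_j^-U_t\psi\,dt.$$
By Lemma 3.3, it follows that $\langle\zeta_j^\pm,w\rangle=-u(N_j^\pm w)$ for every $K$-finite $w$. Similarly, letting $T\to\infty$ in $U_T\eta_i-\eta_i=\int_0^TU_tH_i\psi\,dt$ gives $\langle\eta_i,w\rangle=-u(H_iw)$.

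Put $x_j=\frac12(\zeta_j^++\zeta_j^-)$ and $y_j=\frac12(\zeta_j^+-\zeta_j^-)$. By (3.2),
$$\sum_i\langle\eta_i,p_i\rangle+\sum_j\langle x_j,q_j\rangle=-u\Big(\sum_iH_ip_i+\sum_jP_jq_j\Big)=0.$$
Thus the left-hand side of (3.3) equals $\sum_j\langle y_j,q_j\rangle$.

Subtracting the equations satisfied by $\zeta_j^+$ and $\zeta_j^-$ gives
$$H_0y_j-a_jx_j=K_j\psi=-2a_jq_j.$$
Pair this with $y_j$ and use $\langle H_0y_j,y_j\rangle=0$. We obtain
$$\langle y_j,q_j\rangle=\tfrac12\langle x_j,y_j\rangle\le\tfrac18\|x_j+y_j\|^2=\tfrac18\|\zeta_j^+\|^2 .$$
Summing over $j$ proves (3.3). ∎

## 4. A formula for the excess of volume

Let $f:Y\to M$ have degree one. Let $\tilde Y$ be the induced cover of $Y$ with group $\Gamma$; it is connected, since $f$ is surjective on $\pi_1$. Let $\tilde f:\tilde Y\to X$ be an equivariant lift, and choose $y_0\in\tilde f^{-1}(o)$.

Let $h(Y)\le\operatorname{Ent}(Y,g)$ be the critical exponent of $\sum_\gamma e^{-s\,d(y_0,\gamma y_0)}$. In this section we assume that $h(Y)<h_0$.

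### 4.1. The measures and their logarithms

As in [BCG], consider the equivariant family of finite measures
$$\mu_y=\sum_{\gamma\in\Gamma}e^{-h_0d(y,\gamma y_0)}\,\nu_{\gamma o},\qquad y\in\tilde Y.$$
For almost every $\xi$, the function $\varphi_\xi(y)=h_0^{-1}\log(d\mu_y/d\nu_o)(\xi)$ is finite and $1$-Lipschitz. Put $\omega=d\varphi_\xi$, so that $|\omega|\le1$.

Let $\mathcal C$ be the set of equivariant $n$-Lipschitz maps $F:\tilde Y\to X$. They descend to maps $Y\to M$ homotopic to $f$. For $F\in\mathcal C$, the function
$$u_\xi(y)=\varphi_\xi(y)-b_\xi(F(y))=h_0^{-1}\log\frac{d\mu_y}{d\nu_{F(y)}}(\xi)$$
is $\Gamma$-invariant on $\tilde Y\times\mathcal F$. Evaluating $v$ and $\mathbb E$ at $F(y)$, we put
$$A=dF,\qquad\eta=du_\xi=\omega-\langle v,A\,\cdot\rangle,\qquad e=\mathbb E|\eta|^2,\qquad\tau=\mathbb E(1-|\omega|^2)\ge0,$$
$$L=n\,\mathbb E[v\otimes\omega],\qquad D=n\,\mathbb E[v\otimes\eta]=L-A.$$
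Linear maps carry the Hilbert–Schmidt norm, and $SO$ denotes the set of orientation-preserving linear isometries. By (2.2) and Bessel's inequality, $|L|^2\le n$ and $|D|^2\le ne$.

We measure the distance of $Y$ from $M$ by
$$\theta(F)^2=\int_Y\big(e+\operatorname{dist}(A,SO)^2\big),\qquad\theta(Y)=\inf_{F\in\mathcal C}\theta(F).$$

**Lemma 4.1.** *Let $F\in\mathcal C$ and $H\in\mathfrak a$. Let $u$ be any measurable $\Gamma$-invariant function on $\tilde Y\times\mathcal F$ which is uniformly Lipschitz in the first variable. Then*
$$\int_Y\mathbb E\big[du\wedge F^*(\iota_{v_H}\mathrm{vol}_0)\big]=0.$$

*Proof.* By (2.1), the form $\Theta_\xi=e^{h_0b_\xi}\iota_{v_H}\mathrm{vol}_0$ is closed. Let $u^k$ be the truncation of $u$ to $[-k,k]$. The $(n-1)$-form $\int u^k_\xi\,F^*\Theta_\xi\,d\nu_o(\xi)$ descends to $Y$. Its weak differential is $\int du_\xi^k\wedge F^*\Theta_\xi\,d\nu_o(\xi)$, which therefore has integral zero. Let $k\to\infty$, using dominated convergence. ∎

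For $H=H_0$ the lemma reads $\int_Y\langle\operatorname{cof}A,D\rangle=0$. Since $\int_Y\det A=\operatorname{Vol}(M)$, we obtain, for every $F\in\mathcal C$,
$$\Delta:=\operatorname{Vol}(Y)-\operatorname{Vol}(M)=\int_Y\Phi,\qquad\Phi=1-\det A-\langle\operatorname{cof}A,D\rangle.\tag{4.1}$$

### 4.2. The estimate of the integrand

**Lemma 4.2.** *There are constants $c,C>0$, depending only on $n$, with the following properties.*

*(a) $\Phi\ge c\big(e+\tau+\operatorname{dist}(A,SO)^2\big)-C|D|^2$.*

*(b) Identify the two tangent spaces by an element of $SO$. Write $A=\operatorname{Id}+J$ and $\sigma=\frac12(J+J^T)$. If $r:=|J|^2+e+\tau\le1$, then*
$$\Phi\ge\tfrac n2e+|\sigma|^2+2\langle\sigma,D\rangle-Cr^{3/2}.$$

*Proof.* (a) Put $\omega^\perp=\omega-\langle v,L\,\cdot\rangle$ and $\chi=\tau+\mathbb E|\omega^\perp|^2$. By (2.2),
$$|L|^2=n(1-\chi),\qquad e=\mathbb E|\omega^\perp|^2+|D|^2/n.$$
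Moreover $\Phi=1-\det L+O(|D|^2)$. So it suffices to show that $1-\det L\ge c(\chi+\operatorname{dist}(L,SO)^2)$.

Away from $SO$, this follows from the arithmetic–geometric mean inequality and compactness. Near $SO$, let $1+\lambda_i$ be the singular values of $L$. Then $\sum(2\lambda_i+\lambda_i^2)=-n\chi$, whence
$$-\log\det L=\tfrac n2\chi+|\lambda|^2+O(|\lambda|^3).$$

(b) Expanding $\mathbb E|\omega|^2=1-\tau$ gives
$$-\operatorname{tr}J-\operatorname{tr}D=\tfrac n2(e+\tau)+\langle J,D\rangle+\tfrac12|J|^2.$$
Expanding the determinant and the cofactor gives
$$\Phi=-\operatorname{tr}J-\operatorname{tr}D+\tfrac12\operatorname{tr}J^2+\langle J^T,D\rangle+\tfrac12(\operatorname{tr}D)^2-\tfrac12(\operatorname{tr}J+\operatorname{tr}D)^2+O(r^{3/2}).$$
Substitute the first identity in the second. The claim follows, because $\frac12(|J|^2+\operatorname{tr}J^2)=|\sigma|^2$ and $(\operatorname{tr}J+\operatorname{tr}D)^2=O(r^2)$. ∎

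## 5. The choice of the map

We call $f$ a *$\delta$-approximation* if, for all $y,y'\in\tilde Y$,
$$(1+\delta)^{-1}d(y,y')-\delta\le d_0(\tilde f(y),\tilde f(y'))\le(1+\delta)d(y,y')+\delta.$$

In this section we consider a sequence of degree one $\delta_k$-approximations $Y_k\to M$ such that
$$\delta_k\to0,\qquad h(Y_k)<h_0,\qquad\Delta_k<\tfrac1k\,\theta(Y_k)^2.\tag{5.1}$$
We drop the index $k$ and write $\theta=\theta(Y)$. The symbols $o(\cdot)$ and $O(\cdot)$ refer to $k\to\infty$, and constants $C$ do not depend on $k$. We pass to subsequences freely. Our aim is a map for which $D/\theta$ converges strongly and the limiting strain is divergence-free.

### 5.1. A first map

We shall correct maps by the following rule. Let $F$ be equivariant and Lipschitz, let $W$ be a Lipschitz equivariant vector field along $F$ with $|W|\le1$, and put $F'=\exp_FW$. Identify the tangent spaces at $F(y)$ and $F'(y)$ by parallel transport. The Jacobi equation gives
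$$dF'=dF+\nabla W+O\big(|W|^2(|dF|+|\nabla W|)\big).\tag{5.2}$$

**Lemma 5.1.** *For large $k$ the set $\mathcal C$ is non-empty and $\theta>0$. Moreover $\theta\to0$ and $\operatorname{Vol}(Y)\to\operatorname{Vol}(M)$. For each fixed small $r>0$ and all large $k$, every $r$-ball of $Y$ has volume at least $r^n/C$.*

*Proof.* Embed $M$ isometrically in a Euclidean space. Replace each coordinate $f^a$ of $f$ by $\inf_z[f^a(z)+2d(\cdot,z)]$, and retract onto $M$. This gives a $C$-Lipschitz map at distance $o(1)$ from $f$. Let $F^0$ be its lift close to $\tilde f$.

The functions
$$\varphi^0_\xi=\inf_{z\in\tilde Y}\big[b_\xi(\tilde f(z))+(1+\delta)d(\cdot,z)\big]$$
are $(1+\delta)$-Lipschitz. The difference $u^0=\varphi^0-b\circ F^0$ is $\Gamma$-invariant and uniformly $o(1)$. Put $F^1=\exp_{F^0}(n\,\mathbb E[u^0v])$. By (2.2) and (5.2),
$$dF^1=n\,\mathbb E[v\otimes d\varphi^0]+o(1).$$
Hence $|dF^1|^2\le n+o(1)$, and $F^1\in\mathcal C$.

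If $\theta=0$, then $\Delta=\int_Y(1-\det A)$ vanishes, contrary to (5.1). So $\theta>0$. Since $\theta^2\le C\operatorname{Vol}(Y)$, condition (5.1) gives $\Delta\le o(1)$.

For $A=dF^1$ we have $1-\det A\ge c\operatorname{dist}(A,SO)^2-o(1)$. Integrating, we find that $\Delta\to0$ and that $\operatorname{dist}(A,SO)\to0$ in $L^2$. By Lemma 4.1,
$$\int_Y\langle A,L\rangle=\int_Y\langle\operatorname{cof}A,L\rangle+o(1)=n\operatorname{Vol}(M)+o(1).$$
Since $e\le1-\frac2n\langle A,L\rangle+\frac1n|A|^2$, it follows that $\theta(F^1)\to0$.

Finally, $F^1$ is onto, $n$-Lipschitz and $o(1)$-close to $f$. It therefore maps $B(y,r)$ onto a set containing $B(f(y),r/2)$, which gives the volume bound. ∎

### 5.2. Transport to $M$

Fix $F\in\mathcal C$ with $\theta(F)\le2\theta$. A fixed finite generating set of $\Gamma$ moves $F(y_0)$ by at most $C$. Its displacement function on $X$ is proper, because $\Gamma$ fixes no point at infinity. Hence $F$ stays within distance $C$ of $\tilde f$. In particular, the preimages under $F$ of balls of radius $2$ have bounded diameter and bounded volume.

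Let $\mathcal B\subset Y$ be the set where $F$ is not differentiable or $\operatorname{dist}(A,SO)>\frac12$. Both $\mathcal B$ and $F(\mathcal B)$ have volume $O(\theta^2)$. By the degree formula, almost every point outside $F(\mathcal B)$ has exactly one preimage. Almost every point of $F(\mathcal B)$ has at most one more preimage outside $\mathcal B$ than inside $\mathcal B$. By the area formula, there is thus a set $Y^+\subset Y\smallsetminus\mathcal B$ such that
$$F^{-1}(F(y))=\{y\}\ \text{ for }y\in Y^+,\qquad\operatorname{Vol}(Y\smallsetminus Y^+)+\operatorname{Vol}(M\smallsetminus F(Y^+))=O(\theta^2).$$

We identify $Y^+$ with $F(Y^+)$. We identify their tangent spaces by the isometric factor in the polar decomposition of $A$, so that $\|A-\operatorname{Id}\|_{L^2(Y^+)}=O(\theta)$. The ratio of the two volume forms is bounded above and below, and tends to $1$ in measure. Tensor fields along $F$ are regarded as fields on $M$, by restricting to $Y^+$ and extending by zero.

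Call a sequence of fields $T$ on $Y$ *tame* if $\sup_Y|T|\to0$ and $T/\theta$ is relatively compact in $L^2(M)$. A tame field has $L^2$ norm $O(\theta)$ on $Y$, and $o(\theta)$ on any set whose volume tends to zero. Composition with $A$ preserves tameness.

### 5.3. The barycentric correction

**Lemma 5.2.** *There is a uniformly Lipschitz vector field $W_0$ along $F$ such that $W_0$ and $D-\nabla W_0$ are tame.*

*Proof.* Push $u_\xi$ forward to $X$ by setting
$$\bar u_\xi(x)=\sum_{F(y)=x}\operatorname{sign}(\det A)\,u_\xi(y).$$
For a test vector field $\Psi$, we have $\int\bar u_\xi\operatorname{div}\Psi=-\int\eta_\xi\wedge F^*\iota_\Psi\mathrm{vol}_0$. So $\bar u_\xi$ has locally bounded variation, and
$$|d\bar u_\xi|\le C\big(|\eta_\xi|\,\mathrm{vol}_0+\mathfrak m\big).$$
Here $\mathfrak m$ is the image under $F$ of the volume of $Y\smallsetminus Y^+$. It is independent of $\xi$ and has mass $O(\theta^2)$ on $M$.

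Let $\hat u_\xi$ be the convolution of $\bar u_\xi$ with a smooth radial probability density supported in the unit ball. Write $I\mu(x)=\int_{B(x,1)}d_0(x,\cdot)^{1-n}d\mu$. The standard Poincaré estimates give
$$|\bar u_\xi-\hat u_\xi|\le C\,I|d\bar u_\xi|,\qquad\big(|d\hat u_\xi|+|\nabla d\hat u_\xi|\big)(x)\le C\,|d\bar u_\xi|(B(x,2)).\tag{5.3}$$
By the second estimate, $\mathbb E[v\otimes d\hat u]$ has $C^1$ norm $O(\theta)$ on $M$. Its pull-back by $F$ is therefore tame.

Put $w_\xi=u_\xi-\hat u_\xi\circ F$. These functions are uniformly bounded and uniformly Lipschitz, because $u_\xi$ is $(n+1)$-Lipschitz and the preimages of balls have bounded diameter and volume. On $Y^+$ we have $w=\bar u-\hat u$. So (5.3) shows that $m=(\mathbb Ew^2)^{1/2}$ satisfies
$$m\le C\big(I\sqrt e+\min(1,I\mathfrak m)\big)\qquad\text{on }Y^+.$$

The operator $I$ maps $L^2(M)$ to $L^q(M)$ for some $q>2$, and finite measures to $L^{s}(M)$ for some $s\in(1,2)$. Hence
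$$\|I\sqrt e\|_{L^q}=O(\theta),\qquad\|\min(1,I\mathfrak m)\|^2_{L^2}\le\|I\mathfrak m\|_{L^{s}}^{s}=o(\theta^2).$$
It follows that $m^2/\theta^2$ is equi-integrable on $M$, and that $\int_Ym^2\to0$. The function $m^2$ is uniformly Lipschitz. By the lower bound on volumes of balls in Lemma 5.1, $\sup_Ym\to0$.

Let $\kappa(x,\xi)$ be a smooth $\Gamma$-invariant tensor field. We claim that $\mathbb E[\kappa w]$ is tame. It is bounded by $Cm$. On $Y^+$ it coincides with $\mathbb E[\kappa(\bar u-\hat u)]$, whose $BV$ norm on $M$ is $O(\theta)$. After division by $\theta$ it is thus relatively compact in $L^1(M)$. By equi-integrability it is relatively compact in $L^2(M)$, which proves the claim.

Set $W_0=n\,\mathbb E[wv]$. Differentiating, and using $dw=\eta-d\hat u\circ A$, we get
$$\nabla W_0=D-n\,\mathbb E[v\otimes d\hat u]\circ A+n\,\mathbb E\big[w(\nabla v+h_0\,v\otimes db)\big]\circ A.$$
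The field $W_0$ and the last two terms are tame. ∎

**Proposition 5.3.** *There are maps $F'\in\mathcal C$, at distance $o(1)$ from $F$, with the following properties. Primes denote the quantities of Section 4 attached to $F'$, and $J=A'-\operatorname{Id}$ on $Y^+$.*

1. *$\theta\le\theta(F')\le C\theta$, and $\|J\|_{L^2}=O(\theta)$.*
2. *$D'$ is tame.*
3. *$\frac1{2\theta}(J+J^T)$ converges weakly in $L^2(M)$ to a divergence-free tensor $\sigma_\infty$.*

*Proof.* The symmetric part of $(A-\operatorname{Id}+\nabla W_0)/\theta$ is bounded in $L^2(M)$. Let $\sigma^0$ be a weak limit. By the Berger–Ebin decomposition [BE], there is an $H^1$ vector field $Z$ on $M$ such that $\sigma_\infty=\sigma^0+\operatorname{sym}\nabla Z$ is divergence-free.

Choose smooth fields $Z_k\to Z$ in $H^1$, converging so slowly that $\theta\|Z_k\|_{C^1}\to0$. Put
$$W=W_0+\theta\,Z_k\circ F,\qquad F'=\exp_FW.$$
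Then $W$ and $D-\nabla W$ are tame. Moreover $\nabla W$ is bounded, with $L^2$ norm $O(\theta)$.

Passing from $F$ to $F'$ changes $v$ by $\nabla_Wv+O(|W|^2)$. It multiplies the measure $\nu$ by $1+O(|W|)$. Together with (5.2), this gives
$$\begin{aligned}
A'&=A+\nabla W+\mathcal R,\\
\eta'&=\eta-\langle v,\nabla W\rangle-\langle\nabla_Wv,A\,\cdot\rangle+\mathcal R,\\
D'&=D-\nabla W-n\,\mathbb E[v\otimes\nabla_Wv]\circ A+\mathcal R.
\end{aligned}$$
Here each $\mathcal R$ is $O\big(|W|(|W|+|\nabla W|+\sqrt e)\big)$. It is therefore uniformly $o(1)$, and $o(\theta)$ in $L^2$.

Properties 2 and 3 follow, as do the upper bounds in 1. Finally, $|A'|\le|L'|+|D'|\le\sqrt n+o(1)$. So $F'\in\mathcal C$, and hence $\theta(F')\ge\theta$. ∎

## 6. The lower bound

The main result of this section is a quantitative form of the inequality.

**Theorem 6.1.** *There exist $\delta,c>0$, depending only on $M$, with the following property. If $f:Y\to M$ is a $\delta$-approximation of degree one and $h(Y)<h_0$, then*
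$$\operatorname{Vol}(Y)-\operatorname{Vol}(M)\ge c\,\theta(Y)^2.$$

### 6.1. Passing to the limit

Suppose that the theorem fails. We then have a sequence satisfying (5.1), and maps $F$ and $F'$ as in Section 5. By (4.1), (5.1) and Lemma 4.2(a),
$$\int_Y\tau'=O(\theta^2).\tag{6.1}$$

Let $\eta_\infty$ be a weak limit of $\eta'/\theta$, transported to $M$ by $F$. Since $D'$ is tame, $D'/\theta$ converges strongly in $L^2(M)$. Its limit is $n\,\mathbb E[v\otimes\eta_\infty]$.

**Lemma 6.2.** *The family $\eta_\infty$ is closed and centred, and $\eta_\infty(v)=-\langle\sigma_\infty v,v\rangle$.*

*Proof.* Let $\Xi_\xi$ be a smooth, compactly supported family of $(n-2)$-forms on $X$. Since $\eta'=du'$, we have
$$\iint\eta'_\xi\wedge F^*d\Xi_\xi\,d\nu_o(\xi)=0.$$
The complement of $Y^+$ contributes $O(\theta^2)$. On $Y^+$, replacing $A$ by $\operatorname{Id}$ also costs $O(\theta^2)$, by the Cauchy–Schwarz inequality. Dividing by $\theta$ and passing to the limit shows that $\eta_\infty$ is closed.

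The same reasoning, applied to Lemma 4.1 for the map $F$ and the function $u'$, shows that $\eta_\infty$ is centred.

Finally, on $Y^+$ we have
$$0\le1-|\omega|^2=-2\langle Jv,v\rangle-2\eta'(v)+O\big(|J|^2+|\eta'|^2+|W|^2\big).$$
By (6.1), the function $1-|\omega|^2$ has $L^1$ norm $O(\theta^2)$. Dividing by $\theta$ gives the last assertion. ∎

Theorem 3.1, applied to $p=-\sigma_\infty$, now yields
$$2n\int_M\mathbb E[\eta_\infty(\sigma_\infty v)]\ge-\tfrac n4\|\eta_\infty\|^2.\tag{6.2}$$

### 6.2. Proof of Theorem 6.1

Let $S\subset Y^+$ be the set where $r=|J|^2+e'+\tau'\le\theta$. Since $\int_{Y^+}r=O(\theta^2)$, we have
$$\operatorname{Vol}(Y\smallsetminus S)=O(\theta),\qquad\int_Sr^{3/2}=o(\theta^2).$$
In particular, restriction to $S$ does not change weak limits. By tameness, $\int_{Y\smallsetminus S}|D'|^2=o(\theta^2)$.

Write $\sigma=\frac12(J+J^T)$. We insert Lemma 4.2 in formula (4.1) for $F'$, using (b) on $S$ and (a) on its complement:
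$$\Delta\ge\int_S\Big(\tfrac n2e'+|\sigma|^2+2\langle\sigma,D'\rangle\Big)+c\int_{Y\smallsetminus S}\big(e'+\operatorname{dist}(A',SO)^2\big)-o(\theta^2).$$

The cross term pairs the weakly convergent sequence $\sigma/\theta$ with the strongly convergent sequence $D'/\theta$. By (6.2) and weak lower semicontinuity of the norm,
$$2\int_S\langle\sigma,D'\rangle\ge-\tfrac n4\theta^2\|\eta_\infty\|^2-o(\theta^2)\ge-\tfrac n4\int_Se'-o(\theta^2).$$

On $S$ we have $|\sigma|^2=\operatorname{dist}(A',SO)^2+O(r^{3/2})$. Therefore, for a constant $c'>0$,
$$\Delta\ge c'\,\theta(F')^2-o(\theta^2)\ge(c'-o(1))\,\theta^2.$$
This contradicts (5.1). ∎

### 6.3. Proof of Theorem 1.2

*From (1.1) to the covers.* Fix $r>0$ smaller than a tenth of the systole of $M$, and assume $\varepsilon<r$.

A path of length at most $2r$ in $Y$ is mapped by $f$ into a ball of radius $3r$. Hence $d_0(\tilde f(y),\tilde f(y'))\le d(y,y')+\varepsilon$ whenever $d(y,y')\le2r$ in $\tilde Y$.

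Conversely, suppose that $d_0(\tilde f(y),\tilde f(y'))\le r$. By (1.1), some translate $\gamma y'$ satisfies $d(y,\gamma y')\le d_0(\tilde f(y),\tilde f(y'))+\varepsilon$. Then $\gamma$ moves $\tilde f(y')$ by at most $4r$, so $\gamma=1$.

Subdividing geodesics, and using that $\tilde f$ is onto, we conclude that $f$ is a $\delta$-approximation, with $\delta\to0$ as $\varepsilon\to0$. In particular $h(Y)/h_0\to1$.

Being a $\delta$-approximation is a property of $\tilde f$. We may thus replace $\Gamma$ by the finite index subgroup $\Gamma\cap G$, and assume that $\Gamma\subset G$.

*The inequality.* Rescale $g$ so that $h(Y)=h_0$. This increases $\delta$ by at most a bounded factor. For small $s>0$, Theorem 6.1 applies to $(1+s)^2g$. Letting $s\to0$ gives $\operatorname{Vol}(Y)\ge\operatorname{Vol}(M)$. Since $\operatorname{Ent}(Y,g)\ge h(Y)=h_0$, the inequality follows.

*The equality case.* If equality holds, then $\operatorname{Vol}(Y)=\operatorname{Vol}(M)$. Theorem 6.1 provides uniformly Lipschitz maps $F_s$, homotopic to $f$, such that $\operatorname{dist}(dF_s,SO)\to0$ in $L^2$. A subsequence converges uniformly to a map $F$ homotopic to $f$.

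By weak lower semicontinuity, $|dF|^2\le n$ almost everywhere. On the other hand $\int_Y\det dF=\operatorname{Vol}(Y)$. Hence $dF\in SO$ almost everywhere.

We conclude by Reshetnyak's argument. We have $\operatorname{cof}dF=dF$, and $\operatorname{cof}dF$ is weakly divergence-free, because the degree is invariant under deformations. So $F$ is a Lipschitz weakly harmonic map, and is therefore smooth. It is a local isometry of degree one, hence an isometry.

It remains to undo the passage to $\Gamma\cap G$. The lift $\tilde F$ is at bounded distance from $\tilde f$. For $\gamma$ in the original group, $\gamma\tilde F\gamma^{-1}\tilde F^{-1}$ is thus an isometry of $X$ with bounded displacement. Since $X$ has no Euclidean factor, it is the identity, and $\tilde F$ descends to the original manifolds.

Conversely, a homothety preserves $\operatorname{VolEnt}$. ∎
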